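\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\J}{\mathcal J}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Z}{\mathcal Z}
\newcommand{\M}{\mathtt M}
\newcommand{\N}{\mathtt N}

\title{Discrete Shock Profiles of Arbitrary Strength\\ for Gas Dynamics and Ideal Magnetohydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A discrete shock profile is an exact travelling wave of a difference scheme that joins the two sides of a shock. For systems of conservation laws, the general existence theory has been confined to weak shocks since the work of Majda and Ralston. This paper constructs profiles for shocks of arbitrary strength. For isentropic gas dynamics, every shock has profiles at every rational discrete speed, for both the Lax--Friedrichs (LF) and the Godunov scheme, under the usual invariant-region CFL condition. For the full Euler equations and ideal magnetohydrodynamics (MHD) with $1<\gamma\le2$, every stationary fast shock has profiles for a local LF flux with an explicit viscosity. Every moving fast shock has LF profiles once the viscosity exceeds a threshold that depends on the shock and on the numerator of the discrete speed. The proofs build on Wu's description of admissible states by linear inequalities with a free auxiliary state. Used as a boundary value, the auxiliary state reveals a mountain-pass geometry, and a degree argument then yields the profile.
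\end{abstract}

\section{Introduction}

Consider a system of conservation laws $U_t+F(U)_x=0$ and a conservative scheme
\begin{equation}\label{scheme}
U_j^{n+1}=U_j^n-\lambda\big(\hat F(U_j^n,U_{j+1}^n)-\hat F(U_{j-1}^n,U_j^n)\big),\qquad \lambda=\Delta t/\Delta x .
\end{equation}
The main example is the Lax--Friedrichs (LF) flux
\begin{equation}\label{LF}
\hat F(U,\tilde U)=\tfrac12\big(F(U)+F(\tilde U)-\alpha(\tilde U-U)\big),
\end{equation}
where the viscosity $\alpha$ is a constant or, for the local LF flux, a function of $U$ and $\tilde U$. Let $(U_-,U_+,s)$ be a shock, so that $F(U_+)-F(U_-)=s(U_+-U_-)$. Suppose that its discrete speed is rational:
\begin{equation}\label{speed}
\lambda s=\M/\N,\qquad \M\in\mathbb Z,\quad \N\ge1,\quad \gcd(\M,\N)=1 .
\end{equation}
A \emph{discrete shock profile} is a sequence $(W_k)_{k\in\mathbb Z}$ such that $U_j^n=W_{\N j-\M n}$ solves \eqref{scheme} and $W_k\to U_\pm$ as $k\to\pm\infty$.

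Two systems will be studied. The first is isentropic gas dynamics,
\begin{equation}\label{isen}
U=(\rho,\rho u),\qquad F=(\rho u,\ \rho u^2+p),\qquad p=\rho^\gamma/\gamma,\quad \gamma>1,
\end{equation}
which contains the shallow water equations. The second is one-dimensional ideal MHD,
\begin{equation}\label{mhd}
\begin{aligned}
U&=(\rho,\ \rho u,\ \rho w,\ B,\ E),\\
F&=\big(\rho u,\ \rho u^2+p+\tfrac12|B|^2,\ \rho uw-B_1B,\ uB-B_1w,\ u(E+p+\tfrac12|B|^2)-B_1w\cdot B\big).
\end{aligned}
\end{equation}
Here $w,B\in\mathbb R^2$ are the tangential velocity and magnetic field, the normal field $B_1$ is constant, $v=(u,w)$, and $E=\rho e+\frac12\rho|v|^2+\frac12|B|^2$. The gas is ideal: $p=\rho\theta$ and $e=c_v\theta$, with $c_v=1/(\gamma-1)$ and $1<\gamma\le2$. Setting $B_1=0$ and deleting $w$ and $B$ gives the full Euler equations. All statements and proofs for \eqref{mhd} apply to them.

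Profiles describe how a scheme represents a shock, and their existence is an old question; see the survey \cite{Serre}. Jennings \cite{Jennings} treated monotone schemes for scalar equations. For systems, Majda and Ralston \cite{MR} constructed profiles of weak shocks at rational speeds by a center manifold argument, and Michelson \cite{Michelson} extended this to third-order schemes. Liu and Yu \cite{LY} treated weak shocks at Diophantine speeds. The dependence on the speed is known to be irregular \cite{BBJ}. For strong shocks, profiles are available in special situations, notably for stationary shocks of the Godunov scheme, where they can be written down \cite{BGS}. The linear stability theory \cite{Godillon,Coeuret} allows any amplitude, but it takes the existence of the profile as a hypothesis. \emph{To our knowledge, existence for shocks of arbitrary strength has remained open for the LF scheme, and for moving shocks of the Godunov scheme, even for the system \eqref{isen}.}

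The aim of this paper is to remove the restriction on the amplitude. The results are as follows.
\begin{itemize}
\item For \eqref{isen}, every Lax shock has LF and Godunov profiles at every rational speed. The only assumption is the CFL condition on the smallest invariant region containing $U_\pm$ (Theorem \ref{thm:isen}).
\item For \eqref{mhd}, every stationary fast shock has profiles for the local LF flux. The viscosity may be any fixed multiple, larger than one, of an explicit wave speed estimate (Theorem \ref{thm:steady}).
\item For \eqref{mhd}, every moving fast shock has LF profiles if $\alpha\ge A$ and $\lambda\alpha\le\frac12$, where $A$ depends on the shock and on $\M$ (Theorem \ref{thm:moving}).
\end{itemize}
The first two results involve no small parameter. The third is weaker, because $A$ is neither explicit nor uniform in $\M$.

The starting point is the positivity analysis of Wu \cite{Wu}, later developed into geometric quasilinearization \cite{WS}. There the admissible set of MHD is described by inequalities that are linear in $U$ and contain a free auxiliary state. A flux inequality for two states holds for all auxiliary states, whereas its one-state analogue fails. We use both facts, after enlarging the auxiliary state to include density and temperature. The two-state inequality gives a well-defined fixed point map and controls its entropy dissipation. The failure of the one-state inequality supplies a boundary value for which a truncated problem has no solution. A degree must therefore change as the boundary value moves, and this change produces the profile.

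Several other ingredients are borrowed. The enlarged linear functionals are the relative entropies of Dafermos and DiPerna \cite{Dafermos}. The potential $P$ below and the ordering of the MHD rest points come from the theory of viscous profiles \cite{Germain,CS}, where Mock \cite{Mock} used a topological degree. Truncating a travelling wave problem and fixing its phase is a standard device \cite{BNS}. Entropy inequalities for MHD schemes are proved in \cite{BKW,CWY,LJS}, and no priority is claimed for entropy stability itself.

Section \ref{sec:states} collects the properties of states and shocks that are needed. Section \ref{sec:lattice} proves a general existence theorem. Sections \ref{sec:isen} and \ref{sec:mhd} apply it to \eqref{isen} and \eqref{mhd}, and Section \ref{sec:con} concludes. The algebra of fast shocks is given in the appendix.

\section{Admissible states and shocks}\label{sec:states}

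\subsection{Basic properties}

Let $\G$ be the open convex set of admissible states, and let $(\eta,q)$ be an entropy pair on $\G$ with $\eta''>0$.
\begin{itemize}
\item For \eqref{isen}, $\G=\{\rho>0\}$, $\eta=\frac12\rho u^2+p/(\gamma-1)$ and $q=u(\eta+p)$.
\item For \eqref{mhd}, $\G=\{\rho>0,\ e>0\}$, $\eta=-\rho\sigma$ and $q=u\eta$, where $\sigma=c_v\log\theta-\log\rho$.
\end{itemize}
For an auxiliary state $V\in\G$ put
\begin{gather*}
\ell_V(U,\zeta)=\zeta-\eta(V)-\eta'(V)(U-V),\qquad H(U|V)=\ell_V(U,\eta(U)),\\
Q(U|V)=q(U)-q(V)-\eta'(V)\big(F(U)-F(V)\big).
\end{gather*}
The function $\ell_V$ is affine. The function $H(\cdot|V)$ is convex and is positive except at $V$. Given a shock, define
\begin{gather*}
f=F-sU,\qquad g=q-s\eta,\qquad Q_s=Q-sH,\\
J=f(U_-),\qquad \Z=\{Z\in\G:f(Z)=J\},\qquad P(V)=Q_s(U_-|V).
\end{gather*}
Then
\begin{equation}\label{Pfacts}
\nabla P(V)=\eta''(V)\big(f(V)-J\big),\qquad Q_s(Z|V)=P(V)-P(Z)\quad\text{for }Z\in\Z .
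\end{equation}
The second identity holds because $Q_s(Z|V)-P(V)$ does not depend on $V$. A Galilean change of frame is linear in $U$ and leaves $H$, $Q_s$ and $P$ unchanged, so properties of $P$ may be checked with $s=0$.

\begin{definition}\label{def:mp}
A shock is of \emph{mountain-pass type} if the following hold.
\begin{itemize}
\item[(P1)] All eigenvalues of $F'(U_-)$ exceed $s$.
\item[(P2)] $P(U_+)>0$, and $P(Z)>P(U_+)$ for all $Z\in\Z\setminus\{U_-,U_+\}$.
\item[(P3)] There is a continuous path $V_\tau\in\G$, $0\le\tau\le1$, with $V_0=U_-$ and $P(V_1)<0$, such that $P(V_\tau)<P(U_+)$ whenever $V_\tau\ne U_+$.
\end{itemize}
\end{definition}

The Hessian of $Q_s(\cdot|U_-)$ at $U_-$ is the symmetric matrix $\eta''(F'-sI)$. Hence (P1) gives
\begin{equation}\label{local}
Q_s(U|U_-)>0\qquad\text{for all }U\ne U_-\text{ near }U_- .
\end{equation}
By reflecting $x$ if necessary, we always let the gas enter the shock from the left. The mass flux is then $j=\rho_\pm(u_\pm-s)>0$.

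\begin{proposition}\label{prop:isen}
Every Lax shock of \eqref{isen} is of mountain-pass type. The path can be taken along the ray from $U_-$ through $U_+$.
\end{proposition}

\begin{proof}
Let $s=0$. The Lax inequalities give (P1) and $\rho_-<\rho_+$. The set $\Z$ lies on the line $\rho u=j$. On that line the momentum flux $\Pi(\rho)=j^2/\rho+p$ is strictly convex, so $\Z=\{U_-,U_+\}$. By \eqref{Pfacts},
\[
\frac{dP}{d\rho}=-\frac{j}{\rho^2}\big(\Pi(\rho)-\Pi(\rho_-)\big)
\]
along the line. Thus $P$ increases strictly on $[\rho_-,\rho_+]$ and then decreases strictly to $-\infty$.
\end{proof}

For \eqref{mhd}, mark the components of $V$ by a star. As in \cite{Wu}, let $n^*=(\frac12|v^*|^2,-v^*,-B^*,1)$. Direct expansion gives
\begin{align}
\Psi_U(v^*,B^*)&:=U\cdot n^*+\tfrac12|B^*|^2=\rho e+\tfrac12\rho|v-v^*|^2+\tfrac12|B-B^*|^2,\label{Psi}\\
\Phi_U(v^*,B^*)&:=F(U)\cdot n^*+\tfrac12u^*|B^*|^2-B_1w^*\cdot B^*\notag\\
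&\;=\rho u\big(e+\tfrac12|v-v^*|^2\big)+p(u-u^*)+\tfrac12u^*|B-B^*|^2\notag\\
&\qquad+\big((u-u^*)B-B_1(w-w^*)\big)\cdot(B-B^*).\label{Phi}
\end{align}
Let $\chi(t)=t-1-\log t\ge0$. Since $\eta'(V)=-n^*/\theta^*+(c_v+1-\sigma^*,0,\dots,0)$, we have
\begin{align}
\ell_V(U,\zeta)&=\zeta+\Psi_U/\theta^*+\rho(\sigma^*-c_v-1)+\rho^*,\label{ell}\\
Q(U|V)&=\Phi_U/\theta^*+\rho u(\sigma^*-\sigma-c_v-1)+\rho^*u^*,\label{Qform}\\
H(U|V)&=\frac{\rho|v-v^*|^2+|B-B^*|^2}{2\theta^*}+c_v\rho\,\chi\Big(\frac{\theta}{\theta^*}\Big)+\rho\,\chi\Big(\frac{\rho^*}{\rho}\Big).\label{Hform}
\end{align}

A shock of \eqref{mhd} is called \emph{fast} if (P1) holds and
\[
B_1^2/j<u_+-s<u_--s .
\]
The first inequality says that the downstream flow is super-Alfv\'enic. The definition covers all fast Lax shocks of MHD and all Lax shocks of the Euler equations. The next proposition is proved in Appendix \ref{app}.

\begin{proposition}\label{prop:fast}
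Every fast shock is of mountain-pass type, and $U_+$ is isolated in $\Z$. Moreover, in the frame $s=0$:
\begin{itemize}
\item[(i)] no state with $\rho>0$ and $\theta=0$ has flux $J$;
\item[(ii)] $\Phi_{U_-}>0$ at every point $(0,w,B)$ where $\partial_w\Phi_{U_-}=\partial_B\Phi_{U_-}=0$;
\item[(iii)] the set $\mathcal B=\{U\in\G:u\ge u_+,\ P(U)\le P(U_+)\}$ is compact, and $U_+$ is its only point with $u=u_+$.
\end{itemize}
\end{proposition}

\subsection{Generalized LF splitting properties}

For two states and $\alpha>0$, set
\[
\bar U_\alpha=\frac{U+\tilde U}2-\frac{F(\tilde U)-F(U)}{2\alpha},\qquad
\bar\zeta_\alpha=\frac{\eta(U)+\eta(\tilde U)}2-\frac{q(\tilde U)-q(U)}{2\alpha}.
\]
We need $\bar U_\alpha$ to be admissible, with $\eta(\bar U_\alpha)\le\bar\zeta_\alpha$. For MHD these nonlinear requirements are first replaced by linear ones.

\begin{lemma}[Linear description]\label{lem:linear}
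For \eqref{mhd}, let $U\in\mathbb R^7$ have $\rho>0$, and suppose that $\ell_V(U,\zeta)\ge0$ for all $V\in\G$. Then $U\in\G$ and $\eta(U)\le\zeta$.
\end{lemma}

\begin{proof}
Take $v^*=v$, $B^*=B$ and $\rho^*=1$ in \eqref{ell}. If $e\le0$, then $\ell_V\to-\infty$ as $\theta^*\to0$. Hence $U\in\G$, and the choice $V=U$ gives the inequality.
\end{proof}

The next estimate follows the two-state argument of \cite{Wu}. The additional observation is that $\sqrt{2p}$ can be treated as one more component of the tangential field. Put $b=(B,\sqrt{2p})$, $\mathcal C=\sqrt{(B_1^2+|b|^2)/\rho}$, and
\begin{equation}\label{alpha0}
\alpha_0(U,\tilde U)=\max\{|u|,|\tilde u|\}+\max\{\mathcal C,\tilde{\mathcal C}\}+\frac{|b-\tilde b|}{\sqrt\rho+\sqrt{\tilde\rho}} .
\end{equation}

\begin{lemma}[Two-state inequality]\label{lem:two}
For \eqref{mhd} and all $U,\tilde U,V\in\G$,
\[
|Q(U|V)-Q(\tilde U|V)|\le\alpha_0(U,\tilde U)\big(H(U|V)+H(\tilde U|V)\big).
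\]
\end{lemma}

\begin{proof}
\texttt{Step 1}. Let $\mathcal E=\theta^*H(U|V)$, $X=\sqrt\rho\,(v-v^*)$ and $Y=b-b^*$. We claim that $\mathcal E\ge\frac12(|X|^2+|Y|^2)$. By \eqref{ell}, $\mathcal E=\frac12|X|^2+\frac12|B-B^*|^2+h$, where
\[
h=c_vp+p^*-(c_v+1)\,r\big(1+\log(m/r)\big),\qquad r=\rho\theta^*,\qquad m=(p^{c_v}p^*)^{1/(c_v+1)} .
\]
We have $r(1+\log(m/r))\le m$. Since $c_v\ge1$, the weighted arithmetic--geometric mean inequality gives $(c_v+1)m\le(c_v-1)p+2\sqrt{pp^*}$. Thus $h\ge(\sqrt p-\sqrt{p^*})^2$, which proves the claim.

\texttt{Step 2}. Formulas \eqref{Phi} and \eqref{Qform} can be rearranged as
\[
\theta^*Q(U|V)=u\big(\mathcal E-\tfrac12|Y|^2\big)+\tfrac12u^*|Y|^2+\big[(u-u^*)\,b\cdot Y-B_1(w-w^*)\cdot(B-B^*)\big].
\]
The bracket is at most $\mathcal C|X||Y|\le\mathcal C\mathcal E$ in absolute value. Let $\bar u=(\sqrt\rho\,u+\sqrt{\tilde\rho}\,\tilde u)/(\sqrt\rho+\sqrt{\tilde\rho})$, and write $u^*=\bar u+(u^*-\bar u)$ in the middle term. Then
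\[
\big|u(\mathcal E-\tfrac12|Y|^2)+\tfrac12\bar u|Y|^2\big|\le\max\{|u|,|\tilde u|\}\,\mathcal E .
\]
The same bounds hold for $\tilde U$. What remains of $\theta^*(Q(U|V)-Q(\tilde U|V))$ is $\frac12(u^*-\bar u)(b-\tilde b)\cdot(Y+\tilde Y)$. Its absolute value is at most
\[
\frac{|b-\tilde b|}{\sqrt\rho+\sqrt{\tilde\rho}}\cdot\frac{(|X|+|\tilde X|)(|Y|+|\tilde Y|)}2\le\frac{|b-\tilde b|}{\sqrt\rho+\sqrt{\tilde\rho}}\,(\mathcal E+\tilde{\mathcal E}).
\]
Adding these bounds and dividing by $\theta^*$ gives the result.
\end{proof}

\begin{theorem}[LF splitting with entropy]\label{thm:split}
For \eqref{mhd}, let $U,\tilde U\in\G$ and $\alpha\ge\alpha_0(U,\tilde U)$. Then $\bar U_\alpha\in\G$, $\eta(\bar U_\alpha)\le\bar\zeta_\alpha$, and
\begin{equation}\label{split}
\alpha\,\ell_V(\bar U_\alpha,\bar\zeta_\alpha)\ge\tfrac12(\alpha-\alpha_0)\big(H(U|V)+H(\tilde U|V)\big)\qquad\text{for all }V\in\G .
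\end{equation}
\end{theorem}

\begin{proof}
The left side equals $\frac\alpha2(H(U|V)+H(\tilde U|V))-\frac12(Q(\tilde U|V)-Q(U|V))$, so \eqref{split} follows from Lemma \ref{lem:two}. The density of $\bar U_\alpha$ is positive because $\alpha>\max\{|u|,|\tilde u|\}$. Now apply Lemma \ref{lem:linear}.
\end{proof}

\section{Profiles of lattice schemes}\label{sec:lattice}

In this section $\K$ is a subset of $\G$. For \eqref{isen} we also allow $\K$ to be a compact convex set that contains the vacuum $U=0$ and on which $u$ is bounded. On such a set $F$, $\eta$ and $q$ are continuous, $\eta$ is strictly convex, and $f(0)=0\ne J$.

\subsection{Lattice schemes}

In the frame of the shock, the profile equation is a stationary conservative scheme with a wide stencil. The following definition records the structure that we use.

\begin{definition}
A \emph{lattice scheme} on $\K$ assigns to each sequence $W$ in $\K$ a state $S_k\in\G\cup\K$, a weight $\omega_k>0$, a flux $\J_k$ and an entropy flux $\Q_k$. These are fixed continuous functions of $W_{k-r},\dots,W_{k+r}$. A \emph{solution} is a sequence with $W_k=S_k$ for all $k$. We require:
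\begin{itemize}
\item[(L1)] $\omega_k(W_k-S_k)=\J_{k+1}-\J_k$;
\item[(L2)] $D_k:=\omega_k\big(\eta(W_k)-\eta(S_k)\big)-(\Q_{k+1}-\Q_k)\ge0$;
\item[(L3)] $\J_k=f(U)$ and $\Q_k=g(U)$ when $W\equiv U$;
\item[(L4)] every solution with $D_k=0$ for all $k$ is constant.
\end{itemize}
\end{definition}

Let \eqref{scheme} have a consistent numerical entropy flux $\hat Q$, and assume \eqref{speed}. Write $\hat F_i=\hat F(W_i,W_{i+\N})$ and define
\begin{equation}\label{reduce}
\begin{gathered}
S_k=W_{k+\M}-\lambda(\hat F_{k+\M}-\hat F_{k+\M-\N}),\qquad \omega=\frac1{\N\lambda},\\
\J_k=\frac1\N\sum_{i=k+\M-\N}^{k+\M-1}\hat F_i-\omega\sum_{i=k}^{k+\M-1}W_i .
\end{gathered}
\end{equation}
For $\M<0$ the last sum means $-\sum_{i=k+\M}^{k-1}$. Define $\Q_k$ like $\J_k$, with $\hat Q$ and $\eta(W_i)$ in place of $\hat F$ and $W_i$. Then (L1) and (L3) hold, and (L2) is the usual cell entropy inequality. Solutions are exactly the travelling waves $U_j^n=W_{\N j-\M n}$ of \eqref{scheme}. For the LF flux we take
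\[
\hat Q(U,\tilde U)=\tfrac12\big(q(U)+q(\tilde U)-\alpha(\eta(\tilde U)-\eta(U))\big).
\]

\begin{lemma}\label{lem:LF}
Let $0<a<\alpha\le1/\lambda$ be constants. Suppose that $\bar U_a\in\G\cup\K$ and $\eta(\bar U_a)\le\bar\zeta_a$ for all $U,\tilde U\in\K$. Then the LF scheme defines a lattice scheme on $\K$ whose solutions give travelling waves of \eqref{scheme}. If $\K$ is convex and always contains $\bar U_a$, then $S_k\in\K$.
\end{lemma}

\begin{proof}
With $i=k+\M$,
\begin{equation}\label{convex}
S_k=(1-\lambda\alpha)W_i+\tfrac12\lambda(\alpha-a)(W_{i-\N}+W_{i+\N})+\lambda a\,\bar U_a(W_{i-\N},W_{i+\N}).
\end{equation}
The same convex combination of $\eta(W_i)$, $\eta(W_{i\pm\N})$ and $\bar\zeta_a$ equals $\eta(S_k)+D_k/\omega$. Hence $D_k/\omega$ is at least the gap in Jensen's inequality for \eqref{convex}, which gives (L2).

If $D_k=0$, all states with positive weight in \eqref{convex} equal $S_k$. A solution with $D\equiv0$ therefore has the periods $\M\pm\N$, and also the period $\M$ if $\lambda\alpha<1$. This gives (L4), unless $\lambda\alpha=1$ and $\M,\N$ are both odd.

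In that case the even and odd indices decouple. We then restrict to sequences with $W_{2l}=W_{2l+1}=Y_l$. The quantities $(S_{2l},2\omega,\J_{2l},\Q_{2l})$ form a lattice scheme for $Y$, and (L4) holds because the integers $(\M\pm\N)/2$ are coprime.
\end{proof}

\subsection{The existence theorem}

For any auxiliary state $V\in\G$, put
\[
\Q_k^V=\Q_k-g(V)-\eta'(V)\big(\J_k-f(V)\big).
\]
This equals $Q_s(U|V)$ when $W\equiv U$. By (L1) and (L2), every sequence satisfies
\begin{equation}\label{identity}
\Q^V_{k+1}-\Q^V_k+D_k=\omega_k\big(H(W_k|V)-H(S_k|V)\big).
\end{equation}

Let $V_\tau$ be a path as in (P3), and let $L>r$. A \emph{truncated solution} is a sequence with
\[
W_k=U_-\quad(k\le-L),\qquad W_k=S_k\quad(|k|<L),\qquad W_k=V_\tau\quad(k\ge L).
\]
It is \emph{$\delta$-pinned} if $|W_k-U_-|\le\delta$ for all $k\le0$. Its flux $\J_k$ has one value $J^W$ for $-L<k\le L$. Sum \eqref{identity} from the left with $V=U_-$, and from the right with $V=V_\tau$. For $-L<k\le L$ this gives
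\begin{equation}\label{sums}
-\Q_k^{U_-}=\sum_{i<k}D_i+\sum_{i\le-L}\omega_iH(S_i|U_-),\qquad \Q_k^{V_\tau}\ge\sum_{i\ge k}D_i\ge0 .
\end{equation}
For a $\delta$-pinned solution, the states in the stencil of $k=1-L$ lie within $\delta$ of $U_-$. Evaluating at this index, we get
\begin{equation}\label{budget}
J^W=J+o(1),\qquad 0\le\sum_{i\in\mathbb Z}D_i\le P(V_\tau)+o(1)\qquad\text{as }\delta\to0,
\end{equation}
uniformly in $L$, $\tau$ and $W$.

\begin{theorem}\label{thm:main}
Consider a shock of mountain-pass type with path $V_\tau$. For each $\tau\in[0,1]$ let a lattice scheme be given on a compact set $\K_\tau$ that contains $U_-$ and $V_\tau$. Assume that these schemes have a common $r$ and are jointly continuous in $\tau$ and $W$. Assume also one of the following.
\begin{itemize}
\item[(a)] The sets $\K_\tau$ are convex and Hausdorff continuous in $\tau$, and $S_k\in\K_\tau$ always.
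\item[(b)] $\K_\tau=\overline\Omega\subset\G$ for a fixed open set $\Omega$ containing the path. For some $\delta_0>0$, no $\delta_0$-pinned truncated solution takes a value on $\partial\Omega$.
\end{itemize}
Then for every sufficiently small $\delta>0$ there are a parameter $\tau$ with $V_\tau=U_+$ and a solution $W$ of the scheme with that parameter such that
\[
\lim_{k\to\pm\infty}W_k=U_\pm,\qquad |W_0-U_-|=\delta .
\]
\end{theorem}

\begin{proof}
Fix $\delta$ so small that the closed $\delta$-ball about $U_-$ lies in $\G$, contains no other point of $\Z$, and is a neighborhood on which \eqref{local} holds. Since $P(V_1)<0$, by \eqref{budget} we may also assume that there is no $\delta$-pinned truncated solution for $\tau=1$. In case (b) take $\delta\le\delta_0$.

\texttt{Step 1}. \emph{For each $L>r$ there is a truncated solution with $\max_{k\le0}|W_k-U_-|=\delta$.}

Let $T_\tau$ map $(W_k)_{|k|<L}$ to $(S_k)_{|k|<L}$, the remaining entries being fixed at $U_-$ and $V_\tau$. In case (a), let $\Omega$ be an open ball containing all $\K_\tau$, and first replace each $W_k$ by its nearest point in $\K_\tau$. This projection is jointly continuous. It has no effect at the fixed points considered below, because their entries lie in $\K_\tau$. Let
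\[
\mathcal O=\{(W_k)_{|k|<L}:\ W_k\in\Omega\text{ for all }k,\ \ |W_k-U_-|<\delta\text{ for }k\le0\}.
\]

Take $\tau=0$ and $t\in[0,1]$, and suppose that $W_k=tS_k+(1-t)U_-$ for $|k|<L$. Then $H(W_k|U_-)\le tH(S_k|U_-)$ for these $k$. Summing \eqref{identity} over $\mathbb Z$ with $V=U_-$ gives
\[
\sum_kD_k+(1-t)\sum_{|k|<L}\omega_kH(S_k|U_-)+\sum_{|k|\ge L}\omega_kH(S_k|U_-)\le0 .
\]
If $t<1$, then all $S_k$ equal $U_-$, and so $W\equiv U_-$. If $t=1$, then $W$ is a solution on all of $\mathbb Z$ with $D\equiv0$, and $W\equiv U_-$ by (L4). Hence the Brouwer degree $\deg(I-T_0,\mathcal O,0)$ equals $1$.

The map $T_1$ has no fixed point in $\overline{\mathcal O}$. By homotopy invariance, some $T_\tau$ has a fixed point on $\partial\mathcal O$. It takes no value on $\partial\Omega$, which proves the claim.

Call this solution $W^L$ and its parameter $\tau_L$, and let the maximum be attained at $k_L\le0$. Along a subsequence $L\to\infty$ we have $\tau_L\to\tau$. All values lie in one compact set, so any sequence of translates has a pointwise convergent subsequence. By \eqref{budget}, $\sum_kD_k$ is bounded independently of $L$.

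\texttt{Step 2}. \emph{We have $J^{W^L}\to J$ and $k_L+L\to\infty$.}

The interval $[-2L/3,-L/3]$ contains a block of length $\lfloor\sqrt L\rfloor$ on which the sum of the $D_k$ is $O(L^{-1/2})$. Let $m_L$ be its midpoint. A subsequence of the translates by $m_L$ converges to a solution with $D\equiv0$. By (L4) this is a constant $Z$, and $|Z-U_-|\le\delta$. By \eqref{sums}, $Q_s(Z|U_-)=\lim\Q^{U_-}_{m_L}\le0$. Thus $Z=U_-$ by \eqref{local}. It follows that $J^{W^L}\to J$ and that
\[
\sum_{i<m_L}D_i+\sum_{i\le-L}\omega_iH(S_i|U_-)\to0 .
\]
Suppose that $k_L+L$ is bounded along a subsequence. By the last display, a limit of the sequences $(W^L_{k-L})_k$ is a solution on all of $\mathbb Z$ with $D\equiv0$. It equals $U_-$ for $k\le0$ and has an entry at distance $\delta$ from $U_-$. This contradicts (L4).

\texttt{Step 3}. \emph{The end states.}

Let $W$ be a limit of the translates of $W^L$ by $k_L$. It is a solution of the scheme with parameter $\tau$, and
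\[
\J_k=J,\qquad \sum_kD_k<\infty,\qquad \Q^{V_\tau}_k\ge0,\qquad |W_k-U_-|\le\delta=|W_0-U_-|\quad(k\le0).
\]
By (L4) and (L3), every limit of translates of $W$ towards $\pm\infty$ is a constant in $\Z$. At $-\infty$ this constant lies in the $\delta$-ball, so $W_k\to U_-$. In particular $W$ is not constant, and $\sum_kD_k>0$.

Let $Z$ be any such constant at $+\infty$. Summing \eqref{identity} with $V=U_-$ and using \eqref{Pfacts} gives $P(Z)=\sum_kD_k$. Passing to the limit in $\Q_k^{V_\tau}\ge0$ gives $P(V_\tau)-P(Z)\ge0$. Hence
\[
0<P(Z)\le P(V_\tau)\le P(U_+).
\]
By (P2), $Z=U_+$, and then $V_\tau=U_+$ by (P3). Since $Z$ was arbitrary, $W_k\to U_+$.
\end{proof}

\begin{remark}\label{rem:many}
A sequence takes only countably many values, while $\delta$ ranges over an interval. The theorem therefore gives uncountably many profiles, no two of which are translates of each other.
\end{remark}

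\section{Profiles for isentropic gas dynamics}\label{sec:isen}

For \eqref{isen} let $c=\rho^{(\gamma-1)/2}$ be the sound speed. For $z_1<z_2$, the set
\[
\K(z_1,z_2)=\Big\{U\in\G:\ z_1\le u-\frac{2c}{\gamma-1},\ \ u+\frac{2c}{\gamma-1}\le z_2\Big\}\cup\{0\}
\]
is compact and convex. We call it an invariant region, and we put $a(\K)=\sup_{\K\setminus\{0\}}(|u|+c)$.

We use the following classical facts \cite{Dafermos,DCL,Hoff}. For $U,\tilde U\in\K$, the Riemann problem has a self-similar solution $R(x/t)$ made of shocks, rarefactions and possibly vacuum. It takes values in $\K$, its waves have speeds in $[-a(\K),a(\K)]$, and it depends continuously on the data in $L^1_{\rm loc}$. It satisfies $\eta_t+q_x\le0$, with strictly positive dissipation at every shock. Integrating over the fan, we obtain for $a\ge a(\K)$
\begin{equation}\label{fan}
\bar U_a=\frac1{2a}\int_{-a}^aR\,d\xi\in\K,\qquad \eta(\bar U_a)\le\frac1{2a}\int_{-a}^a\eta(R)\,d\xi\le\bar\zeta_a .
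\end{equation}

\begin{theorem}\label{thm:isen}
Let $(U_-,U_+,s)$ be any Lax shock of \eqref{isen}, and let $\K$ be the smallest invariant region containing $U_\pm$. Let $\lambda s$ be rational. Then uncountably many discrete shock profiles exist
\begin{itemize}
\item[(i)] for the LF scheme, if $a(\K)<\alpha\le1/\lambda$;
\item[(ii)] for the Godunov scheme, if $\lambda a(\K)<\frac12$.
\end{itemize}
\end{theorem}

\begin{proof}
Enlarge $\K$ slightly, so that $U_\pm$ are interior points and the strict inequalities still hold. Write $a=a(\K)$.

\texttt{Step 1}. \emph{Both schemes give lattice schemes with $S_k\in\K$.}

For the LF scheme this follows from \eqref{fan} and Lemma \ref{lem:LF}. The Godunov flux is $\hat F=F(U)-\int_{-a}^0(R-U)\,d\xi$. Put
\[
q^L=q(U)-\int_{-a}^0\big(\eta(R)-\eta(U)\big)d\xi,\qquad q^R=q(\tilde U)+\int_0^a\big(\eta(R)-\eta(\tilde U)\big)d\xi,
\]
and $\hat Q=\frac12(q^L+q^R)$. These functions are continuous, and $q^L-q^R\ge0$ is the entropy dissipated in the fan. Neighboring fans do not meet within one step. Thus $S_k$ is a cell average of an exact solution, and it lies in $\K$.

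The quantity $D_k/\omega$ is the Jensen gap of this average plus $\lambda/2$ times the dissipation of the two adjacent fans. This gives (L2). If a solution has $D\equiv0$, then no fan contains a shock or a rarefaction. Hence $W_{k+\N}=W_k$ and $W_k=S_k=W_{k+\M}$, which gives (L4).

\texttt{Step 2}. \emph{Deformation of the scheme.}

The path of Proposition \ref{prop:isen} may leave $\K$ after passing $U_+$, and the CFL condition may fail there. We therefore change the scheme on that part of the path. Let $\K'\supset\K$ be an invariant region containing the whole path.

Mark the lattice scheme of Step 1 by the superscript $0$. Let the superscript $1$ denote the LF scheme for the flux $f=F-sU$ and the entropy flux $g$, with $(\M,\N)=(0,1)$, viscosity $\alpha'>a(\K')+|s|$ and mesh ratio $1/(2\alpha')$. The Riemann fans of $f$ are those of $F$ shifted by $-s$. By \eqref{fan} and \eqref{convex}, scheme $1$ preserves every invariant region contained in $\K'$, and $D_k^1=0$ forces $W_{k-1}=W_k=W_{k+1}$.

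For $0\le t\le1$, define a scheme on $\K$ by
\[
(\omega,\omega S,\J,\Q)=(1-t)\,(\omega^0,\omega^0S^0,\J^0,\Q^0)+t\,(\omega^1,\omega^1S^1,\J^1,\Q^1).
\]
It satisfies (L1) and (L3). Convexity gives $S_k\in\K$ and $D_k\ge(1-t)D^0_k+tD^1_k$, so (L2) and (L4) hold as well.

Now concatenate four stages.
\begin{enumerate}
\item With scheme $0$, move $V$ along the ray from $U_-$ to a point of $\K$ slightly beyond $U_+$.
\item Increase $t$ from $0$ to $1$.
\item With scheme $1$, enlarge $\K$ continuously to $\K'$ through invariant regions.
\item Move $V$ to the end of the path.
\end{enumerate}
This family satisfies assumption (a) of Theorem \ref{thm:main}. The equality $V_\tau=U_+$ holds only in the first stage, so the profiles obtained belong to the original scheme. By Remark \ref{rem:many} there are uncountably many.
\end{proof}

\section{Profiles for the Euler and MHD equations}\label{sec:mhd}

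For \eqref{mhd} no bounded invariant region is available. We verify assumption (b) instead, with a scheme that does not depend on $\tau$.

\subsection{Stationary shocks}

Consider the local LF flux with a continuous viscosity such that, for some constants $1<\kappa\le\kappa'$,
\begin{equation}\label{visc}
\kappa\,\alpha_0(U,\tilde U)\le\alpha(U,\tilde U)\le\kappa'\alpha_0(U,\tilde U).
\end{equation}
The next lemma plays the role of a Palais--Smale condition.

\begin{lemma}\label{lem:PS}
For a fast shock with $s=0$, there are $\varepsilon>0$ and a compact set $K_0\subset\G$ with the following property. If $U,\tilde U\in\G$ satisfy $|\hat F(U,\tilde U)-J|\le\varepsilon$ and $\alpha H(\tilde U|U)\le\varepsilon$, then $U\in K_0$.
\end{lemma}

\begin{proof}
Take a sequence of pairs with $\hat F\to J$ and $\alpha H(\tilde U|U)\to0$. It suffices to show that a subsequence of the states $U$ converges in $\G$.

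\texttt{Step 1}. The mass component $\hat F_\rho$ tends to $j>0$ and is at most $\alpha(\rho+\tilde\rho)$. Also $H(\tilde U|U)\ge(\sqrt{\tilde\rho}-\sqrt\rho)^2$. Hence $\liminf\alpha\rho>0$, and $\epsilon^2:=H(\tilde U|U)/\rho\to0$. By \eqref{Hform},
\begin{equation}\label{close}
\tilde\rho/\rho=1+O(\epsilon),\quad \tilde\theta/\theta=1+O(\epsilon),\quad |\tilde v-v|=O(\epsilon\sqrt\theta),\quad |\tilde B-B|=O(\epsilon\sqrt p).
\end{equation}
Let $\Pi=\rho u^2+p+\frac12|B|^2$. By \eqref{alpha0}, \eqref{visc} and \eqref{close}, the quantity $\rho\alpha^2$ is comparable to $\Pi+B_1^2$. The normal momentum component of $\hat F$ equals $\Pi+O(\epsilon\rho\alpha^2)$. Therefore $\Pi$ and $\rho\alpha^2$ are bounded. Since $\liminf\alpha\rho>0$, it follows that $\alpha$ is bounded and that $\rho$ is bounded away from zero. Thus $u$, $B$, $p$ and $\theta$ are bounded.

\texttt{Step 2}. Test the numerical flux with a free auxiliary state:
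\[
\hat\Phi(v^*,B^*):=\hat F\cdot n^*+\tfrac12u^*|B^*|^2-B_1w^*\cdot B^*=\tfrac12(\Phi_U+\Phi_{\tilde U})-\tfrac\alpha2(\Psi_{\tilde U}-\Psi_U).
\]
At $(v^*,B^*)=(v,B)$, formulas \eqref{Psi} and \eqref{Phi} and the bounds of Step 1 give
\[
\hat\Phi=c_vpu+O(\epsilon),\qquad \partial_{w^*}\hat\Phi=O(\epsilon),\qquad \partial_{B^*}\hat\Phi=O(\epsilon).
\]
At the same point $\partial_{w^*}\hat\Phi=\hat F_\rho w-\hat F_{\rho w}-B_1B$, so $w$ is bounded. Pass to a subsequence along which $v$, $B$ and $p$ converge. The coefficients of the polynomial $\hat\Phi$ converge to those of $\Phi_{U_-}$.

If $\rho\to\infty$ along a further subsequence, then $u\to0$. The limit $(0,w,B)$ is then a zero of $\Phi_{U_-}$ that is stationary in $(w,B)$, contrary to Proposition \ref{prop:fast}(ii). So we may assume that $\rho$ has a finite positive limit. Then $\tilde U-U\to0$, and the limit state has flux $J$. Its temperature is positive by Proposition \ref{prop:fast}(i).
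\end{proof}

\begin{theorem}\label{thm:steady}
Let $(U_-,U_+,0)$ be any stationary fast shock of \eqref{mhd}, and assume \eqref{visc}. Then there are uncountably many sequences in $\G$ with
\[
\hat F(W_k,W_{k+1})=F(U_-)\quad\text{for all }k,\qquad \lim_{k\to\pm\infty}W_k=U_\pm .
\]
They are discrete shock profiles of \eqref{scheme} for every $\lambda$.
\end{theorem}

\begin{proof}
Let $\alpha_\mp$, $\bar U_\mp$ and $\bar\zeta_\mp$ belong to the pairs $(W_{k-1},W_k)$ and $(W_k,W_{k+1})$, respectively. Define
\[
\J_k=\hat F(W_{k-1},W_k),\quad \Q_k=\hat Q(W_{k-1},W_k),\quad \omega_k=\alpha_-+\alpha_+,\quad \omega_kS_k=\alpha_-\bar U_-+\alpha_+\bar U_+ .
\]
Then (L1) and (L3) hold, and $S_k\in\G$ by Theorem \ref{thm:split}. Taking $V=S_k$ in \eqref{split} gives
\[
D_k=\sum_\pm\alpha_\pm\,\ell_{S_k}(\bar U_\pm,\bar\zeta_\pm)\ge c_0\sum_\pm\alpha_\pm H(W_{k\pm1}|S_k),\qquad c_0=\tfrac12(1-1/\kappa).
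\]
This proves (L2) and (L4) on all of $\G$.

Let $\varepsilon$ and $K_0$ be as in Lemma \ref{lem:PS}; note that $U_-\in K_0$. By \eqref{budget} there is $\delta_0$ such that every $\delta_0$-pinned truncated solution in $\G$ satisfies
\[
|J^W-J|\le\varepsilon,\qquad \sum_{|k|<L}\sum_\pm\alpha_\pm H(W_{k\pm1}|W_k)\le C_0:=\frac{P(U_+)+1}{c_0}.
\]
Hence $W_k\notin K_0$ for at most $C_0/\varepsilon$ indices with $|k|<L$.

Suppose that $|k|<L$ and that $W_{k-1}$ lies in a given compact subset of $\G$. Then $\alpha_-\ge\mathcal C(W_{k-1})$ is bounded below, so $H(W_{k-1}|W_k)$ is bounded above. By \eqref{Hform}, this confines the density and temperature of $W_k$ to compact subsets of $(0,\infty)$, and then bounds its velocity and field. So $W_k$ lies in a compact subset of $\G$ that depends only on the given one.

Starting from $K_0$ and repeating this at most $C_0/\varepsilon$ times, we find a compact set $K_1\subset\G$ that contains all $W_k$ with $|k|<L$. It is independent of $L$, $\tau$ and $W$. Choose a bounded open set $\Omega$ that contains $K_1$ and the path and has $\overline\Omega\subset\G$. Then Theorem \ref{thm:main}(b) applies.
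\end{proof}

\subsection{Moving shocks}

\begin{theorem}\label{thm:moving}
Let $(U_-,U_+,s)$ be any fast shock of \eqref{mhd} with $s\ne0$, and let $\M$ be an integer with $\M s>0$. There is a constant $A$, depending only on the shock and on $\M$, with the following property. If
\[
\alpha\ge A,\qquad \lambda\alpha\le\tfrac12,
\]
and \eqref{speed} holds for some $\N$, then the LF scheme with constant viscosity $\alpha$ has uncountably many discrete shock profiles with values in $\G$.
\end{theorem}

\begin{proof}
Let $\Omega$ be a bounded open convex set with $\K=\overline\Omega\subset\G$. Choose it to contain the path and the set $\mathcal B$ of Proposition \ref{prop:fast}, taken in the frame of the grid. Let $a=\max_{\K\times\K}\alpha_0$, let $\Lambda$ be a Lipschitz constant of $F$ on $\K$, and assume $\alpha\ge\max\{1,2a,\Lambda,|s|\}$. In particular $|\M|\le\N$. By Theorem \ref{thm:split} and Lemma \ref{lem:LF}, \eqref{reduce} is a lattice scheme on $\K$. It remains to verify assumption (b) for large $\alpha$.

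Given $\alpha$ and $\N$, use \eqref{budget} to choose $\delta_0\le\alpha^{-1/4}$ so that every $\delta_0$-pinned truncated solution $W$ in $\K$ satisfies
\[
|J^W-J|\le\alpha^{-1/4},\qquad \sum_kD_k\le P(U_+)+1 .
\]
Below, constants depend only on the shock and on $\M$, and $o(1)$ refers to $\alpha\to\infty$, uniformly in $\N$, $L$, $\tau$ and $W$.

\texttt{Step 1}. \emph{Small local oscillation.}

Let $i=k+\M$. In \eqref{convex}, the states $W_i$ and $W_{i+\N}$ have weights at least $\lambda\alpha/4$. The Jensen gap is therefore at least
\[
\tfrac14\lambda\alpha\Big(\eta(W_i)+\eta(W_{i+\N})-2\eta\big(\tfrac12(W_i+W_{i+\N})\big)\Big)\ge c\lambda\alpha|W_{i+\N}-W_i|^2 .
\]
Thus $\sum_i|W_{i+\N}-W_i|^2\le C\N/\alpha$. Put $U_j^n=W_{\N j-\M n}$. The time levels $n$ modulo $\N$ correspond to the residue classes of $i$. So there is a level $n_0$ with $\sum_j|U^{n_0}_{j+1}-U^{n_0}_j|^2\le C/\alpha$.

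Fix a cell $j_0$, and let $d_j^n=|U_j^{n_0+n}-U_{j_0}^{n_0}|$ for $0\le n\le\N$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{holder}
d_j^n\le C\sqrt{(|j-j_0|+|\M|)/\alpha}\le C_1\alpha^{-1/4}\big(1+(j-j_0)^2/\alpha\big)
\end{equation}
for $n=0$. The same bound holds whenever $U_j^{n_0+n}$ is one of the prescribed entries $U_-$ or $V_\tau$, since that value is also taken at level $n_0$ within $|\M|$ cells of $j$. At all other points the scheme holds, and it gives
\[
d_j^{n+1}\le(1-\lambda\alpha)d_j^n+\tfrac12\lambda(\alpha+\Lambda)(d_{j-1}^n+d_{j+1}^n).
\]
Since $\Lambda\le\alpha$, induction on $n$ yields
\[
d_j^n\le C_1\alpha^{-1/4}(1+\lambda\Lambda)^n\big(1+(j-j_0)^2/\alpha+2\lambda n\big).
\]
Here $\lambda n\le\lambda\N=\M/s$. Every index has the form $\N j-\M(n_0+n)$ with $0\le n<\N$. For two indices at distance at most $2\N$, the cells $j$ differ by at most $|\M|+2$. Hence
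\begin{equation}\label{osc}
|W_k-W_l|\le C\alpha^{-1/4}\qquad\text{for }|k-l|\le2\N .
\end{equation}

\texttt{Step 2}. \emph{An approximate gradient flow.}

Define the averages
\[
Y_k=\frac1{\N^2}\sum_{i=k+\M-\N}^{k+\M-1}\ \sum_{l=i}^{i+\N-1}W_l\in\K .
\]
By \eqref{osc}, $Y_k=W_k+o(1)$. The viscous part of $\J_k$ in \eqref{reduce} is exactly $-\frac12\alpha\N(Y_{k+1}-Y_k)$, and the rest is $f(Y_k)+o(1)$. Therefore
\[
Y_{k+1}-Y_k=\frac2{\alpha\N}\big(f(Y_k)-J+o(1)\big),\qquad -L<k\le L .
\]
In particular the steps are $o(1)$. By \eqref{Pfacts}, for each $\varepsilon>0$ there is $c_\varepsilon>0$ such that, for large $\alpha$,
\begin{equation}\label{ascent}
P(Y_{k+1})-P(Y_k)\ge c_\varepsilon|Y_{k+1}-Y_k|\qquad\text{if }\operatorname{dist}(Y_k,\Z\cap\K)\ge\varepsilon .
\end{equation}

\texttt{Step 3}. \emph{Confinement.}

Write $P_+=P(U_+)$. By (P2) and the isolation of $U_+$, the values of $P$ at the other points of $\Z\cap\K$ stay at a positive distance from $P_+$. So for each small $\varepsilon$ and all large $\alpha$, \eqref{ascent} prevents $P(Y_k)$ from crossing downwards either of the intervals
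\[
[P_++\varepsilon,\ P_++2\varepsilon],\qquad [P_+-2\varepsilon,\ P_+-\varepsilon].
\]
Since $P(Y_L)=P(V_\tau)+o(1)\le P_++o(1)$, we obtain $P(Y_k)\le P_++o(1)$ for all $-L<k\le L$.

The sequence $Y_k$ starts near $U_-$, where $u>u_+$. As long as $u\ge u_+$, it stays within $o(1)$ of $\mathcal B$, by the compactness of $\K$. Suppose that $u$ first drops below $u_+$ at $k=k_1$. Then $Y_{k_1}=U_++o(1)$ by Proposition \ref{prop:fast}(iii), and so $P(Y_k)=P_++o(1)$ for all $k_1\le k\le L$. For small $\varepsilon$, crossing the shell $\varepsilon\le|Y-U_+|\le2\varepsilon$ would raise $P$ by at least $c_\varepsilon\varepsilon/2$, by \eqref{ascent}. This is impossible for large $\alpha$, so $Y_k=U_++o(1)$ for $k\ge k_1$.

In all cases $\operatorname{dist}(W_k,\mathcal B)=o(1)$ for $|k|<L$. Hence $W$ does not touch $\partial\Omega$ once $\alpha\ge A$, and Theorem \ref{thm:main}(b) applies.
\end{proof}

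\section{Conclusions}\label{sec:con}

We have constructed discrete shock profiles without any restriction on the strength of the shock. The argument needs conservation, a strict entropy inequality, compactness, and a mountain-pass property of the shock that does not involve the scheme. For isentropic gas dynamics, it settles existence at all rational speeds for the LF and Godunov schemes under the invariant-region CFL condition. For the Euler and MHD equations, it settles existence for stationary fast shocks and the local LF flux with viscosity \eqref{visc}.

For moving shocks of the Euler and MHD equations the result is partial. A viscosity threshold independent of $\M$ would follow from pointwise bounds on truncated solutions that are uniform in the time period, and we have not proved such bounds. Irrational speeds are not treated, nor are slow, intermediate and switch-on MHD shocks. The degree argument gives no information on uniqueness or stability.

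\appendix
\section{Proof of Proposition \ref{prop:fast}}\label{app}

Let $s=0$, $u_A=B_1^2/j$ and $\Phi=\Phi_{U_-}$. With $w'=w-w_-$ and $B'=B-B_-$, formula \eqref{Phi} becomes
\begin{equation}\label{PhiA}
\begin{aligned}
\Phi(v,B)={}&je_-+\tfrac j2(u-u_-)^2-p_-(u-u_-)\\
&+\tfrac j2\big|w'-B_1B'/j\big|^2+\tfrac12(u-u_A)|B'|^2+(u-u_-)B_-\cdot B' .
\end{aligned}
\end{equation}
It is stationary in $(w,B)$ exactly when
\begin{equation}\label{stat}
jw'=B_1B',\qquad (u-u_A)B'=(u_--u)B_- .
\end{equation}
At such a point with $u=0$, we get $\Phi=je_-+\frac j2u_-^2+p_-u_-+\frac12u_A|B'|^2>0$. This proves (ii).

\texttt{Step 1}. \emph{Reduction to one variable.}

For $u\ne u_A$ the stationary point is unique, and for $u>u_A$ it is the strict minimum in $(w,B)$. The stationary value is
\[
\varphi(u)=\varphi_0(u)-\frac{\beta}{u-u_A},\qquad \beta=\tfrac12|B_-|^2(u_--u_A)^2,
\]
where $\varphi_0$ is a quadratic polynomial with leading coefficient $j/2$. For $u>0$ put $\Theta(u)=u^{\gamma-1}\varphi(u)$. Then
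\begin{equation}\label{dTheta}
u^{2-\gamma}\Theta'(u)=R_0(u)+\beta\,\frac{(2-\gamma)u+(\gamma-1)u_A}{(u-u_A)^2},\qquad R_0=(\gamma-1)\varphi_0+u\varphi_0' .
\end{equation}
The function $R_0$ is a strictly convex quadratic. The last term in \eqref{dTheta} is nonnegative. It equals $\beta(2-\gamma)/(u-u_A)+\beta u_A/(u-u_A)^2$, so it is convex for $u>u_A$.

By \eqref{Qform}, every state in $\G$ with $u>0$ and $\Phi(v,B)>0$ satisfies
\begin{equation}\label{PA}
\frac Pj=c_v\,\chi\Big(\frac{\Phi}{je}\Big)+\chi\Big(\frac{\rho u}j\Big)+c_v\log\frac{u^{\gamma-1}\Phi}{\Theta(u_-)},\qquad \Theta(u_-)=u_-^{\gamma-1}je_->0 .
\end{equation}

\texttt{Step 2}. \emph{States with flux $J$.}

Let $Z$ have $\rho>0$, $\theta\ge0$ and $F(Z)=J$. Then $\rho u=j$ and $\Phi_Z=\Phi$. By \eqref{Phi}, the point $(v,B)$ of $Z$ satisfies \eqref{stat}, together with $\Phi=je$ and $\partial_u\Phi=-p$.

If $u\ne u_A$, this means $\varphi(u)=je$ and $\varphi'(u)=-p$. So $Z$ is determined by $u$, and $\Theta'(u)=0$ because $(\gamma-1)je=pu$. On $(u_A,\infty)$ the right side of \eqref{dTheta} is strictly convex, so its only zeros there are $u_+$ and $u_-$. Hence $U_\pm$ are the only such states with $u>u_A$, and $U_+$ is isolated in $\Z$. Moreover, $\Theta$ increases strictly on $(u_A,u_+]$, decreases strictly on $[u_+,u_-]$, and then increases to $+\infty$. In particular $P(U_+)>0$ by \eqref{PA}.

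If $u<u_A$, then \eqref{dTheta} gives $R_0(u)\le0$ and $R_0(u_+)\le0$. So $R_0<0$ on $(u,u_+)$, and
\[
\Theta(u)\ge u^{\gamma-1}\varphi_0(u)>u_+^{\gamma-1}\varphi_0(u_+)\ge\Theta(u_+)>0 .
\]
Thus $e>0$, and $P(Z)>P(U_+)$ by \eqref{PA}.

If $u=u_A$, then \eqref{stat} forces $B_-=0$, so $\beta=0$. Now \eqref{PhiA} gives $je=\varphi_0(u_A)$ and $-p=\varphi_0'(u_A)+\frac12|B|^2$, whence $R_0(u_A)\le0$. This is impossible, because for $\beta=0$ the roots of $R_0$ are $u_\pm>u_A$.

This proves (P2) and (i).

\texttt{Step 3}. \emph{The path.}

Let $u$ decrease from $u_-$. Take $(w,B)$ from \eqref{stat}, and put $\rho=j/u$ and $e=\varphi(u)/j$. As long as $\varphi>0$, these states are admissible, and
\[
P=jc_v\log\big(\Theta(u)/\Theta(u_-)\big).
\]
If $\beta>0$, then $\varphi\to-\infty$ as $u\downarrow u_A$. If $\beta=0$, we continue with $w'=B'=0$ on all of $(0,u_-]$; then $\Theta$ increases strictly on $(0,u_+]$ and tends to $0$ as $u\downarrow0$. In both cases we may stop at some $u<u_+$ with $0<\Theta(u)<\Theta(u_-)$. Along this path $P$ has its strict maximum at $U_+$, and it is negative at the end. This proves (P3).

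\texttt{Step 4}. \emph{The set $\mathcal B$.}

For $u\ge u_+$ we have $u^{\gamma-1}\Phi\ge\Theta(u)\ge\Theta(u_-)$, so all three terms in \eqref{PA} are nonnegative. On $\mathcal B$ the last term gives $u^{\gamma-1}\Phi\le\Theta(u_+)$. This bounds $u$, and then it bounds $(w,B)$ by \eqref{PhiA}. The other two terms confine $e$ and $\rho$ to compact subsets of $(0,\infty)$. So $\mathcal B$ is compact.

Finally, if $u=u_+$, then \eqref{PA} gives $P\ge P(U_+)$. Equality requires \eqref{stat}, $\Phi=je$ and $\rho u=j$, that is, $U=U_+$. This proves (iii). \qed

\end{document}
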